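\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{known}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}

\title{On Repeated Distances in the Hyperbolic Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article we study how often one distance can occur among $n$ points of the hyperbolic plane. Using the units of a totally real class field tower, we prove that every prescribed distance can occur at least $c\,n\log n/(\log\log n)^{3/2}$ times, whereas the construction of Swanepoel and Valtr gives $c\,n\sqrt{\log n}$. For transcendental parameters and points with algebraic ordinates, we show that our bound is optimal up to a factor $\sqrt{\log\log n}$. We also show that, under the analogous hypothesis on the sphere, the order $n\sqrt{\log n}$ cannot be exceeded.
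\end{abstract}

\section{Introduction}
\renewcommand{\thetheo}{\Alph{theo}}

In 1946, Erd\H{o}s \cite{Erd} asked how many times the same distance can occur among $n$ points of the Euclidean plane. His conjecture that the answer is $n^{1+o(1)}$ was recently disproved by means of class field towers \cite{OAI,Rem,Saw}. The counterexamples are pieces of additive groups of translations, and they have no direct counterpart in the two other planes of constant curvature. We show here that towers can nevertheless be used in the hyperbolic plane, and for every value of the distance.

\subsection{} We begin with some notation. Let $\HH=\{(x,y)\in\R^2\ |\ y>0\}$ be the upper half-plane, with the distance given by
\begin{equation}\label{dist}
\cosh d\big((x,y),(x',y')\big)=1+\frac{(x-x')^2+(y-y')^2}{2yy'}.
\end{equation}
We call $x$ the abscissa and $y$ the ordinate of $(x,y)$. For $\delta>0$ and a finite set $\PP\subset\HH$, the \emph{distance graph} of $\PP$ joins two points of $\PP$ when they are at distance $\delta$. Let $e_\delta(\PP)$ be its number of edges, and put
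$$u_\delta(n)=\max_{\#\PP=n}e_\delta(\PP).$$
As $\HH$ has no similarities other than its isometries, each value of $\delta$ gives a different problem. The same is true on the unit sphere, where the distance is an angle $\theta\in(0,\pi)$. The letters $c$ and $C$ denote positive absolute constants.

\subsection{} The upper bound $O(n^{4/3})$ of Spencer, Szemer\'edi and Trotter \cite{SST} holds in all three geometries, since the proof of Sz\'ekely \cite{Sze} applies to each of them. A power saving is now known in the Euclidean case \cite{OAI2}. On the sphere, Erd\H{o}s, Hickerson and Pach \cite{EHP} answered a question of Leo Moser by showing that every angle can occur $c\,n\log^*n$ times, and the right angle $c\,n^{4/3}$ times. The first of these bounds was improved in 2004:

\begin{known}[Swanepoel--Valtr \cite{SV}]
For every $\theta\in(0,\pi)$ and every $n\geq2$, there are $n$ points on the unit sphere spanning at least $c\,n\sqrt{\log n}$ pairs at distance $\theta$.
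\end{known}

Their argument only needs a one-parameter group of isometries, so it carries over to $\HH$ as follows. Take $m$ distinct ordinates $y_1,\dots,y_m$ close to $1$, and let $x_{jl}$ be the horizontal displacement of a segment of length $\delta$ joining the ordinates $y_j$ and $y_l$. There are at most $m2^{m(m-1)/2}$ points of the form
\begin{equation}\label{svset}
\Big(\sum_{j<l}\varepsilon_{jl}x_{jl},\ y_i\Big),\qquad \varepsilon_{jl}\in\{0,1\},\quad 1\leq i\leq m,
\end{equation}
and each of them is at distance $\delta$ from at least $m-1$ others. Hence $u_\delta(n)\geq c\,n\sqrt{\log n}$. To our knowledge, this is the best lower bound available for all $\delta$. Our main result replaces the exponent $1/2$ of the logarithm by $1-o(1)$.

\begin{theo}\label{main}
There is an absolute constant $c>0$ such that, for every $\delta>0$ and every $n\geq n_0(\delta)$,
$$u_\delta(n)\geq c\,\frac{n\log n}{(\log\log n)^{3/2}}.$$
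This bound is attained by sets whose ordinates are algebraic numbers.
\end{theo}

One can also ask that every point have many neighbours.

\begin{coro}\label{every}
For every $\delta>0$ and every $n\geq n_1(\delta)$, there is a set of $n$ points of $\HH$ in which each point is at distance $\delta$ from at least $c\log n/(\log\log n)^{3/2}$ others.
\end{coro}

\subsection{} We do not determine the order of magnitude of $u_\delta(n)$. In particular we cannot decide whether it exceeds $n^{1+c}$, as it does in the Euclidean plane. We can however show that Theorem \ref{main} is almost optimal in the class of sets where it is proved.

\begin{theo}\label{upper}
Let $\PP\subset\HH$ be a set of $n\geq3$ points. Suppose that $\cosh\delta$ is transcendental over the field generated by the ordinates of the points of $\PP$. Then
$$e_\delta(\PP)\leq C\,\frac{n\log n}{\log\log n}.$$
\end{theo}

For example, $\cosh1$ is transcendental. So the largest number of unit distances among $n$ points of $\HH$ with algebraic ordinates is $n\log n$ divided by a factor lying between $c\log\log n$ and $C(\log\log n)^{3/2}$.

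The sphere behaves differently. Call height of a point of the unit sphere of $\R^3$ its third coordinate.

\begin{theo}\label{sphere}
Let $\PP$ be a set of $n\geq2$ points of the unit sphere. Suppose that $\cos\theta$ is transcendental over the field generated by the heights of the points of $\PP$. Then at most $C\,n\sqrt{\log n}$ pairs of points of $\PP$ are at distance $\theta$.
\end{theo}

The spherical version of \eqref{svset}, with heights and longitudes in place of ordinates and abscissas, works with rational heights close to $0$. Therefore Theorem \ref{sphere} is sharp up to the constant.

\subsection{} Let us explain where the gain in Theorem \ref{main} comes from. In \eqref{svset}, each pair of ordinates needs its own displacement, and each displacement doubles the size of the set. But the dilations $(x,y)\mapsto(\eta x,\eta y)$ are isometries of $\HH$, so the displacement between the ordinates $y$ and $sy$ is $yf(s)$ for a function $f$ of the ratio alone. If the ordinates lie in the ring of integers $\OO_K$ of a number field, then all the displacements with ratio $s$ lie in the single module $\OO_Kf(s)$. We take for ordinates and ratios units of a field of degree about $\log m$ in a class field tower. Then $m$ ratios require only $m$ modules, and each of them multiplies the size of the set by $\exp(O((\log m)^{3/2}))$.

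Several ingredients are borrowed. The use of towers in this subject is due to \cite{OAI}. Boxes of units in totally real fields of bounded root discriminant are those of the sum-product counterexample of Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}. Almost invariant subsets of the affine group were used in incidence geometry by Murphy \cite{Mur}, and we extract them from functions by the level set argument of Namioka \cite{Nam}. The principle behind Theorems \ref{upper} and \ref{sphere}, namely that independent edge directions force a distance graph to be sparse, comes from the work of Matou\v{s}ek \cite{Mat} and of Alon, Buci\'c and Sauermann \cite{ABS} on typical norms.

\medskip

The article is arranged in the following way. Section \ref{basic} contains three elementary lemmas. In \S\ref{towers} we produce many small units in a class field tower. Theorem \ref{main} and its corollary are proved in \S\ref{proofA}, and the two upper bounds in \S\ref{transc}.

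\setcounter{theo}{0}
\renewcommand{\thetheo}{\arabic{section}.\arabic{theo}}

\section{Basic facts on almost invariant sets}\label{basic}

It is easier to construct almost invariant functions than almost invariant sets. The first two lemmas pass from the former to the latter.

\begin{lemma}\label{level}
Let $T_1,\dots,T_N$ be maps from a set $X$ to itself. Let $F:X\to\R_{\geq0}$ be a non zero function with finite support, such that
$$\sum_{j=1}^N\sum_{x\in X}\min\big(F(x),F(T_jx)\big)\geq\alpha\sum_{x\in X}F(x).$$
Then the support of $F$ contains a non empty set $A$ such that
$$\sum_{j=1}^N\#\{x\in A\ |\ T_jx\in A\}\geq\alpha\,\#A.$$
\end{lemma}

\begin{proof}
For $0\leq\tau<\max F$, the set $A_\tau=\{x\ |\ F(x)>\tau\}$ is not empty. The integrals over $\tau$ of $\sum_j\#\{x\in A_\tau\ |\ T_jx\in A_\tau\}$ and of $\alpha\,\#A_\tau$ are the two sides of the hypothesis. So one of the $A_\tau$ is suitable.
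\end{proof}

\begin{lemma}\label{lattice}
Let $\Lambda$ be a discrete subgroup of $\R^D$ and let $a_1,\dots,a_N$ be elements of $\Lambda$, not necessarily distinct. Let $w:\R^D\to\R_{\geq0}$ be a bounded measurable function with positive integral, vanishing outside a compact set $W$. Suppose that
$$\int\min\big(w(x),w(x+a_j)\big)\,dx\geq\frac12\int w(x)\,dx\qquad(1\leq j\leq N).$$
Then there is a finite non empty set $A\subset\Lambda$, contained in a translate of $W$, such that
$$\sum_{j=1}^N\#\{v\in A\ |\ v+a_j\in A\}\geq\frac N2\,\#A.$$
\end{lemma}

\begin{proof}
For $z\in\R^D$ and $v\in\Lambda$ put $F_z(v)=w(z+v)$, and
$$G(z)=\sum_{j=1}^N\sum_{v\in\Lambda}\min\big(F_z(v),F_z(v+a_j)\big)-\frac N2\sum_{v\in\Lambda}F_z(v).$$
By hypothesis, the integral of $G$ over a fundamental domain of $\Lambda$ is non negative. The function $G$ vanishes where $F_z=0$, and $F_z\neq0$ on a set of positive measure. Hence there is a point $z$ with $F_z\neq0$ and $G(z)\geq0$. Apply Lemma \ref{level} to $F_z$, whose support lies in $W-z$.
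\end{proof}

\begin{lemma}\label{mindeg}
A graph with $n$ vertices and at least $\Delta n>0$ edges has a non empty subgraph in which all the degrees are at least $\Delta$.
\end{lemma}

\begin{proof}
Delete vertices of degree less than $\Delta$, one at a time, as long as there are any. If all the vertices were deleted, the graph would have fewer than $\Delta n$ edges.
\end{proof}

\section{On class field towers}\label{towers}

\subsection{} We need totally real fields of large degree with a small regulator. They are supplied by the two following results.

\begin{theo}[Golod--Shafarevich, in the form of {\cite{Roq}}]\label{GS}
Let $k$ be a number field with $r$ archimedean places. If the $2$-rank of the class group of $k$ is at least $2+2\sqrt{r+1}$, then the maximal $2$-extension of $k$ unramified at all places, archimedean or not, is infinite.
\end{theo}

\begin{theo}[Louboutin \cite{Lou}]\label{Lou}
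For any number field $K$ of degree $D\geq2$ and discriminant $d_K$,
$$\operatorname{Res}_{s=1}\zeta_K(s)\leq\left(\frac{e\log|d_K|}{2(D-1)}\right)^{D-1}.$$
\end{theo}

\begin{coro}\label{fields}
There is an absolute constant $C_0\geq1$ such that, for every power of two $D\geq2$, there exists a totally real field of degree $D$ whose regulator is at most $C_0^D$.
\end{coro}

\begin{proof}
Put $\rho=\sqrt{5\cdot13\cdot17\cdot29\cdot37\cdot41\cdot53}$ and $k=\Q(\rho)$. The seven primes are congruent to $1$ modulo $4$. So $k$ has discriminant $\rho^2$, and $\Q(\sqrt5,\sqrt{13},\dots,\sqrt{53})$ is an everywhere unramified extension of $k$ with group $(\mathbb{Z}/2\mathbb{Z})^6$. As $6>2+2\sqrt3$, Theorem \ref{GS} applies to $k$.

An infinite pro-$2$-group has open subgroups of index any power of two. We thus get a totally real field $K$ of degree $D$ with $d_K=\rho^D$. Let $h$ be its class number and $R$ its regulator. The residue of $\zeta_K$ at $1$ is $2^{D-1}hR/\sqrt{d_K}$, so Theorem \ref{Lou} gives
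$$R\leq\rho^{D/2}\left(\frac{eD\log\rho}{4(D-1)}\right)^{D-1}\leq\Big(\frac e2\sqrt\rho\,\log\rho\Big)^D.\qedhere$$
\end{proof}

\subsection{} Let $K$ be one of these fields, and let $\sigma_1,\dots,\sigma_D$ be its embeddings. We identify $K$ with a subfield of $\R$ by $\sigma_1$. Let $U$ be the group of units of $\OO_K$ which are positive under this identification, and put
$$\lambda(u)=\big(\log|\sigma_1u|,\dots,\log|\sigma_Du|\big).$$
The homomorphism $\lambda$ is injective on $U$. Its image is a lattice in the hyperplane where the coordinates add up to zero. The projection $\Lambda'$ of this image on the first $D-1$ coordinates is a lattice of $\R^{D-1}$ of covolume $R$. We write $\|\cdot\|$ for the Euclidean norm, and we put $b=3C_0$.

\begin{prop}\label{units}
Let $\delta>0$. If $D\geq D_0(\delta)$, there are at least $2^D$ units $s\in U$ such that
$$e^{-\delta}<s<e^\delta\qquad\text{and}\qquad\|\lambda(s)\|\leq4b\sqrt D.$$
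\end{prop}

\begin{proof}
Put $\delta'=\min(\delta,1)$. Let $\Omega\subset\R^{D-1}$ be defined by
$$0\leq x_1\leq\frac{\delta'}2,\qquad0\leq x_2,\dots,x_{D-1}\leq b,\qquad\Big|\sum_{i=2}^{D-1}\Big(x_i-\frac b2\Big)\Big|\leq b\sqrt D.$$
A uniform variable on $[0,b]$ has variance $b^2/12$. By Chebyshev's inequality, the last condition removes at most one twelfth of the box defined by the other ones. Hence $\Omega$ has volume at least $\delta'b^{D-2}/4$. The mean number of points of $\Lambda'$ in a translate of $\Omega$ is $\operatorname{vol}(\Omega)/R$. So some translate contains at least
$$\frac{\delta'b^{D-2}}{4C_0^D}=\frac{\delta'}{36C_0^2}\,3^D$$
points of $\Lambda'$, which is at least $2^D$ for $D$ large enough.

Divide the corresponding units by one of them. For each quotient $s$, the first coordinate of $\lambda(s)$ has absolute value at most $\delta'/2<\delta$. The next $D-2$ coordinates have absolute value at most $b$. The last one is minus the sum of the others, so its absolute value is at most $1/2+2b\sqrt D\leq3b\sqrt D$. Therefore $\|\lambda(s)\|^2\leq10b^2D$.
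\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofA}

We will deduce Theorem \ref{main} from the following statement, in which $C_1=60b$.

\begin{prop}\label{block}
Let $\delta>0$, let $D\geq D_0(\delta)$ be a power of two, and let $1\leq m\leq2^D$ be an integer. There is a non empty set $\PP\subset\HH$ with algebraic ordinates such that
$$\#\PP\leq\exp(C_1mD^{3/2})\qquad\text{and}\qquad e_\delta(\PP)\geq\frac m4\,\#\PP.$$
\end{prop}

\subsection{The ordinates} Let $K$ be the field of degree $D$ given by Corollary \ref{fields}. Choose a set $S$ of $m$ units as in Proposition \ref{units}, and put
$$Y=4\pi b\sqrt D,\qquad M=e^{2Y}.$$
The first step is to find a set of ordinates which is almost invariant under multiplication by $S$.

\begin{lemma}\label{ordinates}
There is a finite non empty set $\Sigma\subset U$ such that $|\sigma_i\eta|\leq M$ for all $\eta\in\Sigma$ and all $i$, and such that the set
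$$\mathcal{E}=\{(s,\eta)\in S\times\Sigma\ |\ s\eta\in\Sigma\}$$
has at least $\frac m2\,\#\Sigma$ elements.
\end{lemma}

\begin{proof}
Let $\phi(x)=\prod_{i=1}^D\cos(\pi x_i/2Y)$ on the cube $W=[-Y,Y]^D$, and $\phi=0$ outside. This function is Lipschitz. Its partial derivatives are pairwise orthogonal in $L^2(\R^D)$, and each has norm $(\pi/2Y)\|\phi\|_{L^2}$. Writing $\phi_a(x)=\phi(x+a)$, we thus have
$$\|\phi_a-\phi\|_{L^2}\leq\Big\|\sum_ia_i\,\partial_i\phi\Big\|_{L^2}=\frac{\pi\|a\|}{2Y}\,\|\phi\|_{L^2}.$$
For $a=\lambda(s)$ with $s\in S$, we have $\pi\|a\|\leq Y$. The Cauchy--Schwarz inequality then gives
$$\int|\phi_a^2-\phi^2|\leq\|\phi_a-\phi\|_{L^2}\,\|\phi_a+\phi\|_{L^2}\leq\int\phi^2.$$
Consequently
$$\int\min(\phi^2,\phi_a^2)=\int\phi^2-\frac12\int|\phi_a^2-\phi^2|\geq\frac12\int\phi^2.$$

Apply Lemma \ref{lattice} to $w=\phi^2$, to the group $\lambda(U)$ and to the $m$ vectors $\lambda(s)$. We obtain a set $\lambda(\Sigma)$ contained in a translate of $W$, for which $\#\mathcal{E}\geq\frac m2\#\Sigma$. Dividing $\Sigma$ by one of its elements does not change this inequality. After doing so, $\lambda(\Sigma)$ contains $0$, hence lies in $[-2Y,2Y]^D$.
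\end{proof}

\subsection{The abscissas} We embed $\OO_K$ in $\R^D$ by $(\sigma_1,\dots,\sigma_D)$. A non zero integer has norm at least $1$ in absolute value. Hence the open unit cubes centred at the points of $\OO_K$ are disjoint, and a cube of side $B$ contains at most $(B+1)^D$ points of $\OO_K$. In particular
\begin{equation}\label{sizeSigma}
\#\Sigma\leq(2M+1)^D.
\end{equation}

\begin{lemma}\label{abscissas}
There is a non empty set $A\subset\OO_K$ with $\#A\leq(2DM+1)^D$ such that
$$\sum_{(s,\eta)\in\mathcal{E}}\#\{a\in A\ |\ a+\eta\in A\}\geq\frac12\,\#\mathcal{E}\cdot\#A.$$
\end{lemma}

\begin{proof}
Let $w$ be the characteristic function of a cube of side $B=2DM$. For $\eta\in\Sigma$, the proportion of this cube which is covered by its translate by $\eta$ is
$$\prod_{i=1}^D\Big(1-\frac{|\sigma_i\eta|}B\Big)\geq1-\frac{DM}B=\frac12.$$
Apply Lemma \ref{lattice} to $w$, to the group $\OO_K$ and to the family of vectors $\eta$ indexed by $(s,\eta)\in\mathcal{E}$.
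\end{proof}

\subsection{Proof of Proposition \ref{block}} Put $t=\cosh\delta$. For $e^{-\delta}<s<e^\delta$ the number $2ts-s^2-1$ is positive. Let $f(s)$ be its positive square root, and define a map of $\HH$ to itself by
$$T_s(x,y)=\big(x+yf(s),\ sy\big).$$
By \eqref{dist}, every point $P$ satisfies
$$\cosh d(P,T_sP)=1+\frac{f(s)^2+(s-1)^2}{2s}=t,$$
so $T_sP$ is at distance $\delta$ from $P$. The unordered pair $\{P,T_sP\}$ determines $P$, which is its point of smaller abscissa, and it determines $s$, which is the ratio of the ordinates. Hence every finite set $\PP\subset\HH$ satisfies
\begin{equation}\label{edges}
e_\delta(\PP)\geq\sum_{s\in S}\#\{P\in\PP\ |\ T_sP\in\PP\}.
\end{equation}

The numbers $f(s)$ may be linearly dependent over $K$, so we count abscissas with multiplicity. For $x\in\R$, let $\nu(x)$ be the number of families $(a_r)_{r\in S}\in A^S$ such that
$$\sum_{r\in S}a_rf(r)=x.$$
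Define $F(x,y)=\nu(x)$ if $y\in\Sigma$, and $F(x,y)=0$ otherwise. The sum of the values of $F$ is $\#\Sigma\cdot(\#A)^m$.

Fix $(s,\eta)\in\mathcal{E}$, and consider the families $(a_r)\in A^S$ with $a_s+\eta\in A$. Replacing $a_s$ by $a_s+\eta$ maps them injectively into $A^S$, and adds $\eta f(s)$ to the sum $\sum a_rf(r)$. So the number of these families whose sum is $x$ is at most $\min(\nu(x),\nu(x+\eta f(s)))$. Since $\eta$ and $s\eta$ both lie in $\Sigma$, we get
$$\sum_{x\in\R}\min\big(F(x,\eta),F(T_s(x,\eta))\big)\geq(\#A)^{m-1}\,\#\{a\in A\ |\ a+\eta\in A\}.$$
Summing over $\mathcal{E}$ and using Lemmas \ref{abscissas} and \ref{ordinates}, we obtain
$$\sum_{s\in S}\sum_{P\in\HH}\min\big(F(P),F(T_sP)\big)\geq\frac12\,\#\mathcal{E}\cdot(\#A)^m\geq\frac m4\sum_{P\in\HH}F(P).$$
By Lemma \ref{level} and \eqref{edges}, the support of $F$ contains a non empty set $\PP$ with $e_\delta(\PP)\geq\frac m4\#\PP$. Its ordinates lie in $\Sigma$, so they are algebraic.

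It remains to bound its size. By \eqref{sizeSigma} and Lemma \ref{abscissas},
$$\#\PP\leq\#\Sigma\cdot(\#A)^m\leq(2DM+1)^{D(m+1)}.$$
Moreover $\log(2DM+1)\leq\log(3D)+8\pi b\sqrt D\leq30b\sqrt D$. Therefore $\log\#\PP\leq60\,b\,mD^{3/2}$.\hfill$\Box$

\subsection{End of the proof}\label{end} Let $n$ be large in terms of $\delta$. Take for $D$ the power of two such that $\log_2\log n\leq D<2\log_2\log n$, and put
$$m=\left\lfloor\frac{\log n}{C_1D^{3/2}}\right\rfloor.$$
Then $D\geq D_0(\delta)$ and $1\leq m\leq\log n\leq2^D$, and we have $m\geq c\log n/(\log\log n)^{3/2}$. Proposition \ref{block} gives a set $\PP$ of at most $n$ points. Take $\lfloor n/\#\PP\rfloor$ disjoint horizontal translates of $\PP$. They contain at least $n/2$ points, and they span at least $mn/8$ pairs at distance $\delta$. Adding points of ordinate $1$ until there are exactly $n$ points proves Theorem \ref{main}.\hfill$\Box$

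\subsection{Proof of Corollary \ref{every}} Choose $D$, $m$ and $\PP$ as in \S\ref{end}, with $\lfloor\sqrt n\rfloor$ in place of $n$. By Lemma \ref{mindeg}, $\PP$ has a subset $\mathcal{Q}$ of cardinality $q\leq\sqrt n$ in which every point has at least $m/4$ neighbours. Put $k=\lceil n/q\rceil$ and $r=kq-n$. Then $0\leq r\leq q-1\leq k-1$.

Place $k$ congruent copies of $\mathcal{Q}$ one after the other, in such a way that $r$ of them meet the union of the previous copies in exactly one point and the others do not meet it. This is possible because, when a copy is rotated about a common point, only finitely many angles create a second common point. The union has $kq-r=n$ points, and each of them has at least $m/4$ neighbours.\hfill$\Box$

\section{On transcendental distances}\label{transc}

Both upper bounds are obtained by counting walks in the distance graph. Transcendence makes the displacements independent, so that the end of a walk remembers the edges which were used.

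\begin{lemma}\label{indep}
Let $E$ be a subfield of $\C$. Let $a_1,\dots,a_N\in E^\times$ be non squares lying in pairwise distinct classes modulo squares.
\begin{enumerate}
\item The numbers $\sqrt{a_j}$ are linearly independent over $E$.
\item For each $j$, let $u_j\in E(\sqrt{a_j})$ be an element of norm $1$ over $E$ which is not a root of unity. Then the $u_j$ are multiplicatively independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=E(\sqrt{a_1},\dots,\sqrt{a_N})$. The relations $g\sqrt{a_j}=\chi_j(g)\sqrt{a_j}$ define pairwise distinct characters $\chi_j$ of $\operatorname{Gal}(L/E)$, and we have $gu_j=u_j^{\chi_j(g)}$. Non zero eigenvectors for distinct characters are linearly independent. Apply this to the $E$-vector space $L$ and to the $\Q$-vector space $L^\times\otimes\Q$.
\end{proof}

\subsection{Proof of Theorem \ref{upper}} Put $t=\cosh\delta$. Let $k$ be the algebraic closure in $\C$ of the field generated by the ordinates, so that $t$ is transcendental over $k$. Define the \emph{type} of an edge joining $(x,y)$ and $(x',y')$ as
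$$\tau=\frac12\Big(\frac y{y'}+\frac{y'}y\Big)\in k.$$
By \eqref{dist}, we have
\begin{equation}\label{step}
x'-x=\pm\sqrt{2yy'}\,\sqrt{t-\tau}.
\end{equation}
A given point has at most two neighbours with a given ordinate. The type determines the ratio $y'/y$ up to inversion, so the point lies on at most four edges of a given type.

Put $\Delta=e_\delta(\PP)/n$. We may suppose that $\Delta\geq12$. By Lemma \ref{mindeg}, we can work in a subgraph where all the degrees are at least $\Delta$. Fix a point $P_0$ of this subgraph and put $\ell=\lfloor\Delta/12\rfloor$. Consider the walks $P_0,P_1,\dots,P_\ell$, with $P_i=(x_i,y_i)$, whose ordinates are pairwise distinct and whose edges have pairwise distinct types $\tau_1,\dots,\tau_\ell$. At the $i$th step these conditions exclude at most $2i+4(i-1)\leq\Delta/2$ neighbours. So there are at least $(\Delta/2)^\ell$ such walks.

We claim that they have distinct ends. By \eqref{step},
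$$x_\ell-x_0=\sum_{i=1}^\ell\varepsilon_i\sqrt{2y_{i-1}y_i}\,\sqrt{t-\tau_i},\qquad\varepsilon_i=\pm1.$$
The coefficients $\varepsilon_i\sqrt{2y_{i-1}y_i}$ are non zero elements of $k$. The polynomials $t-\tau$ are pairwise non proportional primes of $k[t]$, so the first part of Lemma \ref{indep} applies with $E=k(t)$. Hence $x_\ell$ determines the set of triples $(\tau_i,\varepsilon_i,y_{i-1}y_i)$.

Now $\tau_i$ and $y_{i-1}y_i$ determine the unordered pair $\{y_{i-1},y_i\}$. As the ordinates are distinct, these pairs are the edges of a simple path starting at $y_0$, and so they determine the sequence $y_0,\dots,y_\ell$. The signs then determine the abscissas, which proves the claim.

We obtain $n\geq(\Delta/2)^{\lfloor\Delta/12\rfloor}$, and therefore $\Delta\leq C\log n/\log\log n$.\hfill$\Box$

\subsection{Proof of Theorem \ref{sphere}} Put $t=\cos\theta$, and let $k$ be the algebraic closure in $\C$ of the field generated by the heights. A point at distance $\theta$ from a pole has height $\pm t\notin k$. So the poles lie on no edge, and we discard them. Write the other points as $(\sqrt{1-z^2}\,e^{i\varphi},z)$, and call $|z|$ the \emph{level} of such a point. Define the \emph{type} of an edge joining the heights $z$ and $z'$ as $\tau=(p,q)$, where
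$$p=zz',\qquad q=\sqrt{(1-z^2)(1-z'^2)}>0.$$
Along this edge we have $q\cos(\varphi'-\varphi)=t-p$.

Thus a given point has at most two neighbours of a given height, and at most four of a given level. Since $z^2z'^2=p^2$ and $z^2+z'^2=1+p^2-q^2$, the type determines the unordered pair of levels $\{|z|,|z'|\}$. We say that it \emph{involves} these levels. In particular a point lies on at most four edges of a given type.

For each type $\tau$, fix a root $u_\tau$ of the equation $u+u^{-1}=2(t-p)/q$. Along an edge of type $\tau$, we have $e^{i(\varphi'-\varphi)}=u_\tau^{\pm1}$. The number $u_\tau$ is transcendental over $k$, and it is an element of norm $1$ of
$$k(t)\Big(\sqrt{(t-p-q)(t-p+q)}\Big).$$
The polynomials under the root are squarefree, monic and pairwise distinct. By the second part of Lemma \ref{indep}, the $u_\tau$ are multiplicatively independent.

Let $\Delta n$ be the number of edges. We may suppose that $\Delta\geq200$, and we pass to a subgraph where all the degrees are at least $\Delta$. Fix a point $P_0$ of it, and put $h=\lfloor\Delta/100\rfloor$ and $\ell=h^2-1$. Say that a walk $P_0,\dots,P_j$ is \emph{admissible} if its edges have pairwise distinct types and if each level is that of $P_i$ for at most $h$ indices $i$. In an admissible walk, each level is involved in at most $2h$ of the types used.

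Let us count the ways of extending an admissible walk of length $j<\ell$. At most $h$ levels have already been reached $h$ times, which excludes at most $4h$ neighbours of $P_j$. The types already used exclude at most $8h$ neighbours. As $12h\leq\Delta/2$, there are at least $(\Delta/2)^\ell$ admissible walks of length $\ell$.

The longitude of $P_\ell$ differs from that of $P_0$ by the argument of $\prod u_\tau^{\pm1}$, where the product runs over the types used. By independence, $P_\ell$ determines the set of these types. Given this set, each step can be made in at most $4\cdot2h$ ways. Hence at most $(8h)^\ell$ admissible walks have the same end, and
$$n\geq\Big(\frac\Delta{16h}\Big)^\ell\geq6^{h^2-1}.$$
This gives $\Delta\leq C\sqrt{\log n}$.\hfill$\Box$

\medskip

Let us end with a remark on the two proofs. In $\HH$ a type is a ratio of ordinates, and many pairs of ordinates can share it. On the sphere a type determines the two levels it involves. This is why the construction of \S\ref{proofA} has no spherical analogue with algebraic heights and transcendental $\cos\theta$. Any improvement on the bound of Swanepoel and Valtr for such angles has to use heights which depend on $\theta$.

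\end{document}
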